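# Non-Clairvoyant Scheduling with Precedence and Packing Constraints: The Power and Limits of Predicting the Graph

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study non-clairvoyant scheduling with arbitrary precedence constraints and ask what a prediction of the precedence graph is worth. For $n$ jobs whose processing rates obey $d$ packing constraints, we give a randomized algorithm for total weighted completion time that is $\mathrm{polylog}(nd)$-competitive given the graph. This covers dedicated machines, multiple resources and coflows with dependencies. Two lower bounds delimit the result. First, on $m$ related machines every algorithm has competitive ratio $\Omega(m^{1/4-\varepsilon})$, even for a known series-parallel graph of polynomial size. The previous bound was $\Omega(\log m/\log\log m)$. Together, our bounds show that the optimal ratio under packing constraints is $(\log nd)^{\Theta(1)}$. Second, the graph has no short substitute: already on a single machine, every description of the graph and weights with $n^{o(1)}$ bits per job leaves a polynomial competitive ratio.

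## 1 Introduction

The jobs of a cloud workflow depend on each other and compete for processors, memory and bandwidth. A scheduler rarely knows how long a job will run. If it also learns of a job only after the job's predecessors have finished, its competitive ratio for total weighted completion time is linear in the number of jobs [MV09].

Lassota, Lindermayr, Megow and Schlöter [LLMS23] asked for the least additional information that removes this obstacle. For out-forests they found that one number per job suffices, namely the total weight of its successors. For in-trees the same number leaves a lower bound of $\Omega(\sqrt n)$. With the entire graph, constant ratios are possible on identical machines [GGKS19, JW24].

Much less is known beyond identical machines. Without precedence constraints, non-clairvoyance costs only a constant factor under arbitrary packing constraints [IKM18, JLZ26]. With a general precedence graph, we know of no published subpolynomial guarantee, even if the graph is given and each job has a dedicated machine. We therefore ask:

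> *How much must a scheduler know about an arbitrary precedence graph, and in which machine environments is that knowledge enough?*

### 1.1 Problem Definition and Prediction Models

An instance has a set $J$ of $n$ jobs with sizes $p_j\ge0$ and weights $w_j\ge 0$, a directed acyclic graph $G$ on $J$, and a nonnegative $d\times n$ matrix $(a_{ij})$ of resource demands. We write $j\prec k$ if $j$ is a predecessor of $k$, and $S(j)=\{k: j\preceq k\}$. The width $\omega$ is the size of a largest antichain.

The *front jobs* $F_t$ are the unfinished jobs without unfinished predecessors at time $t$. A schedule gives them rates $R_j^t\ge 0$ subject to
$$\sum_{j} a_{ij}R_j^t\le 1\qquad\text{for every resource } i\in[d].$$
Job $j$ completes at the time $C_j$ when it has received $p_j$ units of processing. A job of size zero completes as soon as its predecessors have completed. We minimize $\sum_j w_jC_j$. The makespan is the special case in which one final job carries all the weight.

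We scale so that $\max_i a_{ij}=1$ for every $j$, which makes $p_j$ the time that $j$ needs on its own. We assume that nonzero sizes are at least $1$. Any known positive lower bound would serve, and the ratios do not depend on it.

The model includes a single machine, identical machines ($d=n+1$), multidimensional resources and flows on fixed routes. It also includes *dedicated machines*, where each job has one eligible machine, that is, preemptive job shops with an arbitrary precedence graph.

Algorithms are *non-clairvoyant*: they learn $p_j$ only when $j$ completes. An algorithm is $\rho$-competitive if $\mathbb E[\mathrm{Alg}]\le\rho\cdot\mathrm{Opt}$ on every fixed instance. With *online* precedence constraints, a job, its weight and its demands are revealed when its predecessors have completed, and edges are never revealed. We consider two kinds of predictions, neither of which says anything about sizes.

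- *Graph predictions* describe the jobs, weights, demands and precedence graph. A correct graph prediction gives the classical model with known precedence constraints.
- *Short predictions* are arbitrary strings of $B$ bits, computed from $G$ and $w$ and handed over at time $0$. For weights in $\{0,1\}$, the static and adaptive weight and weight order predictions of [LLMS23] can be derived from $O(\log n)$ bits per job.

### 1.2 Our Results

Table 1 gives an overview. All our lower bounds hold for randomized algorithms.

**Table 1.** Competitive ratios for arbitrary precedence graphs with correct predictions.

| Prediction | Environment | Bound | Reference |
|---|---|---|---|
| Graph | one machine; identical machines | at most $2$; at most $3$ | [JW24] |
| Graph | $d$ packing constraints | $O(\log^9(nd))$ | Theorem 3.1 |
| Graph | dedicated machines | $\Omega(\log n/\log\log n)$ | Proposition 4.1 |
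| Graph | $m$ related machines, $n=\mathrm{poly}(m)$ | $\Omega(m^{1/4-\varepsilon})$ | Theorem 4.2 |
| Any $n^{34/33}/10$ bits | one machine | $\Omega(n^{1/33})$ | Theorem 5.1 |

**The graph suffices under packing constraints.** Our main result is a polylogarithmic competitive ratio for every precedence graph and every system of polynomially many packing constraints. It extends to online release dates and can be made robust against wrong predictions.

Random delays are the usual way to avoid collisions on resources. In a general graph, however, a job waits for its slowest predecessor, so delays must be coordinated among jobs with common successors. The right coordination depends on the unknown sizes.

We let every job, at every time scale, launch *agents* at exponentially increasing random rates. An agent tries to finish the predecessors of its job by launching agents of the next smaller scale, and it quits when it has used too much of some resource. The waiting times add up over the scales instead of multiplying.

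The main difficulty is that work is done by the earliest of many agents, which favors agents with unusual random choices. We overcome this with a congestion bound that survives conditioning on any decreasing event (Lemma 3.6).

**Limits.** Related machines need exponentially many packing constraints, and there the graph does not suffice. This is an exponential separation from dedicated machines, and it determines the optimal ratio for $d$ constraints up to the exponent (Corollary 4.3). We also show that no analogue of the weight predictions of [LLMS23] can work for general graphs, however it is encoded.

### 1.3 Further Related Work

Garg, Gupta, Kumar and Singla [GGKS19] gave the first constant ratio for a known graph on identical machines. Jäger and Warode [JW24] improved it to $3$, and to $2$ on one machine. Im, Kulkarni and Munagala [IKM18] introduced scheduling under packing constraints. Without precedence constraints, the best ratios are now $4$ in general and, for uniform release dates, $2$ on unrelated machines [JLZ26].

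For makespan with online precedence constraints, the optimal ratio is $\Theta(\sqrt m)$ on related machines and $m$ for restricted assignment [Jaf80, AE02]. Closest to our work, Gupta, Kumar and Singla [GKS21] gave a non-clairvoyant algorithm for bags of tasks on related machines, and a lower bound of $\Omega(\log m/\log\log m)$ for known graphs. Section 4 builds on their random tree. The offline problem on dedicated machines is studied in [DKR+22, GRT26]. Our concern is information rather than running time.

We borrow random delays from [LMR94, SSW94], exponential shifts from [MPX13], and the duplicated processing of predecessor sets from [LR02]. Section 3.2 uses doubling [HSSW97] and a local-ratio argument [BE85]. The norm calculus in Section 4 goes back to [PM96]. Section 5 uses a design in the style of [NW94] and follows the pattern of lower bounds based on induced matchings [GKK12].

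## 2 Robustness via Time-Sharing

The time-sharing argument of [PSK18, LLMS23] carries over to packing constraints. It allows us to concentrate on correct predictions afterwards.

**Proposition 2.1.** *For every algorithm $\mathcal A$ with predictions, there is an algorithm whose cost on every instance is at most twice the minimum of $\omega\cdot\mathrm{Opt}$ and the cost of $\mathcal A$.*

*Proof.* The rates $R_j^t=1/|F_t|\ge1/\omega$ are feasible. They complete each job within $\omega$ times the length of the longest chain ending in it, so they cost at most $\omega\cdot\mathrm{Opt}$. Run this rule and $\mathcal A$ at half speed, each with its own record of progress. Drop $\mathcal A$ if it proposes infeasible rates, in which case we regard its cost as infinite. Every completion time is at most twice the one under either rule. ∎

## 3 Graph Predictions

**Theorem 3.1.** *Given a correct graph prediction, there are randomized non-clairvoyant algorithms for $d$ packing constraints with competitive ratio $O(\log^9(nd))$ for total weighted completion time and $O(\log^6(nd))$ for makespan.*

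We first state a result on a discretized problem, then derive Theorem 3.1 from it, and finally prove it. Let $L=\lceil\log_2(nd)\rceil$ and $\kappa=7L$. By adding jobs of size and weight zero, we assume that $n$ exceeds a large absolute constant.

We use three standard facts about a Poisson process $\Pi$ with finite intensity measure $\nu$ [LP17].

- **Mecke equation.** For $f\ge0$, we have $\mathbb E\sum_{z\in\Pi}f(z,\Pi-z)=\int\mathbb E f(z,\Pi)\,\nu(dz)$.
- **Harris inequality.** If $f$ does not decrease and $f'$ does not increase when points are added, and both are square integrable, then $\mathbb E[ff']\le\mathbb Ef\cdot\mathbb Ef'$.
- **Exponential formula.** For bounded $y$, we have $\mathbb E\exp\big(\sum_{z\in\Pi}y(z)\big)=\exp\int(e^{y}-1)\,d\nu$.

### 3.1 Plans and the Makespan

Fix a *horizon* $D>0$ and let $\delta=D/n$. View job $j$ as a chain of $\max\{1,\lceil p_j/\delta\rceil\}$ *pieces*. Pieces inherit the precedence constraints and demands of their jobs. The *load* of a set $X$ of pieces on resource $i$ is $a_i(X)=\sum_{v\in X}a_{iv}$, and we put $\|X\|=\max_i a_i(X)$.

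To execute a piece means to give its job $\delta$ units of processing, idling once the job is complete. Afterwards we know whether this was the job's last piece.

A *plan* is a randomized rule that executes a *batch* $B_t$ of pieces in each step $t=1,2,\dots$. It executes each piece at most once, and only after all preceding pieces have been executed in earlier steps. It chooses $B_t$ using only its random bits and its knowledge of which executed pieces were last pieces. A batch with $\|B_t\|\le\kappa$ can be carried out in time $\kappa\delta$, using rates $1/\kappa$.

**Theorem 3.2.** *There is a number $T=O(nL^5)$ such that for every horizon $D$ and every $H\subseteq J$ with its induced order, there is a plan for $H$ with $T$ steps and $\|B_t\|\le\kappa$ for all $t$ that has the following property. If $H$ has a schedule of length at most $D$, then the plan executes all pieces of $H$ with probability at least $1-(nd)^{-4}$.*

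For the makespan, run this plan for $H=J$ and $D=1,2,4,\dots$. Each attempt takes time $T\kappa\delta=O(L^6)D$. Once $D\ge\mathrm{Opt}$, it fails with probability at most $(nd)^{-4}$. The expected makespan is therefore $O(L^6)\,\mathrm{Opt}$.

### 3.2 Total Weighted Completion Time

Fix an optimal schedule. For a horizon $D$, call a job *timely* if this schedule completes it by time $D$, and *late* otherwise. Let $W^*(D)$ be the weight of the late jobs. We want to finish most of the timely weight without knowing which jobs are timely.

Let $\gamma=80L$ and $\rho=\lceil\log_2(8n)\rceil$. We pad plans with empty steps so that $T\ge2\gamma n$.

**Algorithm 1 (an epoch with horizon $D$).** Let $A$ be the set of unfinished jobs and $W=w(A)>0$. For $\tau=W,W/2,\dots,W/2^{\rho-1}$, run the following *round*.

1. Let $U$ be the set of unfinished jobs $u$ with $w(A\cap S(u))>\tau/2$.
2. For each $k\in A$, create a Poisson number of *threads* with target $k$, with mean $\gamma w_k/\tau$. Each thread runs an independent plan from Theorem 3.2 for $\{u\in U:u\preceq k\}$. It is delayed by a uniformly random number of steps from $\{0,\dots,T-1\}$ and has a budget of $1$.
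3. Do the following in each of $2T$ steps. While the batches of the surviving threads have total load above $2\kappa^2$ on some resource $i$, decrease their budgets continuously, each at a rate equal to the load of its batch on $i$. Cancel a thread when its budget reaches zero. Then carry out the surviving batches in time $2\kappa^2\delta$.
4. While some unfinished job $u$ has $w(A\cap S(u))>\tau/2$, remove $S(u)$ from $A$.

The set $U$ contains all unfinished predecessors of its members, so the threads respect the precedence constraints. By Line 4, every round starts with $w(A\cap S(u))\le\tau$ for all unfinished $u$.

**Lemma 3.3.** *An epoch takes time $O(L^8)D$ and leaves an expected unfinished weight of at most $8\rho\,W^*(D)+W/4$.*

*Proof.* The duration is $\rho\cdot2T\cdot2\kappa^2\delta=O(L^8)D$. Condition on the history before some round, and call a thread timely or late according to its target. With probability at least $1-(nd)^{-2}$, the following three events hold. The first two refer to the threads' runs without cancellation.

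(a) *Every timely thread executes all its pieces.* Its jobs are timely, so they have a schedule of length at most $D$. The expected number of threads is at most $8n\gamma$. By Theorem 3.2, the event fails with probability at most $8n\gamma(nd)^{-4}$.

(b) *In every step, the timely threads have total load at most $\kappa^2$ on every resource.* The pieces of all timely jobs have load at most $D/\delta+n=2n$. Each job belongs to at most $\gamma$ threads in expectation. A thread executes a given piece in a given step with probability at most $1/T$. The load $Y$ in question thus has mean at most $2n\gamma/T\le1$. Each thread contributes at most $\kappa$, so the exponential formula gives $\mathbb Ee^{Y/\kappa}\le e$. The event fails with probability at most $2Td\,e^{1-\kappa}$.

(c) *For all $s\ge1$ and all jobs $u_1,\dots,u_s$ such that $A\cap\bigcup_jS(u_j)$ has weight above $s\tau/2$, more than $\gamma s/4$ threads have their target in this set.* Here $A$ is taken at the start of the round. The number of such threads is Poisson with mean above $\gamma s/2$. By a Chernoff bound, the event fails with probability at most $\sum_{s\ge1}n^se^{-\gamma s/16}$.

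Assume that all three events hold, and let $\beta$ be the number of late threads. By (b), whenever budgets decrease, the late threads together pay at least as much as the timely ones. Hence at most $\beta$ timely threads are cancelled. By (a), at most $2\beta$ threads fail to finish their jobs.

Suppose that Line 4 picks $u_1,\dots,u_s$. Each pick removes a weight in $(\tau/2,\tau]$. Each $u_j$ lies in $U$ and is still unfinished, so all threads with a target in $S(u_j)$ have failed. By (c), we have $\gamma s/4\le2\beta$, and the removed weight is at most $8\beta\tau/\gamma$. Since $\mathbb E\beta\le\gamma W^*(D)/\tau$, the round removes an expected weight of at most $8W^*(D)+W(nd)^{-2}$.

After the last round, each unfinished job in $A$ has weight at most $W/2^\rho\le W/(8n)$. The claim follows because $\rho(nd)^{-2}\le1/8$. ∎

*Proof of Theorem 3.1.* Run epochs with horizons $2^x$ for $x=0,1,\dots$. Once no weight remains, finish the other jobs arbitrarily. Let $W_x$ be the expected unfinished weight at the start of epoch $x$. Lemma 3.3 gives $W_{x+1}\le8\rho W^*(2^x)+W_x/4$. Multiplying by $2^{x+1}$ and summing yields
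$$\sum_x2^xW_x\le2W_0+32\rho\sum_x2^xW^*(2^x).$$
The last sum is at most $2\,\mathrm{Opt}$. Also $W_0\le\mathrm{Opt}$, because a job that is unfinished at time $0$ cannot complete before time $1$. The expected cost is at most $O(L^8)\sum_x2^xW_x=O(L^9)\,\mathrm{Opt}$. ∎

The same proof handles online release dates in the model of [GGKS19], where no job is released before its predecessors. Start epoch $x$ no earlier than time $2^x$, and use only the jobs released by then. All other jobs are late, so they add at most $W^*(2^x)$ to the bound of Lemma 3.3.

### 3.3 Full Proof of Theorem 3.2

Add to $H$ a final job that has one piece, has no demands, and succeeds all other jobs. Let $h=\lceil\log_2(2n+1)\rceil$ and $K=2L^2$. For a *level* $\ell\in\{0,\dots,h\}$, put
$$\Delta_\ell=2^{\ell+1},\qquad\sigma_\ell=160\,hK\Delta_\ell,\qquad\mu_{\ell,s}=\frac{(1+1/\sigma_\ell)^s}{16\,hn\Delta_\ell}\quad(s=0,1,\dots).$$
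These rates satisfy
$$\mu_{\ell,s}=\mu_{\ell,0}+\frac1{\sigma_\ell}\sum_{s'<s}\mu_{\ell,s'}.\tag{1}$$
Let $r_\ell$ be the least integer with $\sum_{s\le r_\ell}\mu_{\ell,s}\ge K$. This sum is at most $2K$. Since $\sigma_\ell\mu_{\ell,0}=10K/n$, we have $r_\ell=O(\sigma_\ell\log n)=O(2^\ell L^4)$.

Define $T_0=1$ and $T_\ell=2(r_\ell+T_{\ell-1})$. Then $T_h=O(2^hhL^4)=O(nL^5)$.

An *agent* has a level $\ell$, a target job $k$ and a *start state* $X$. The start state is a set of pieces, closed under predecessors, that the agent treats as already executed. The agent runs for $T_\ell$ steps. We write $B_t$ for its batches and $E_t=B_1\cup\dots\cup B_t$.

**Algorithm 2 (an agent).** If $\ell=0$, execute the first piece of $k$ outside $X$, provided that there is one and that all its predecessors lie in $X$. If $\ell\ge1$, run two consecutive *phases* of $r_\ell+T_{\ell-1}$ steps each, as follows.

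1. Let $X'$ consist of $X$ and all pieces that the agent has executed so far.
2. For every job $j\preceq k$ and every $s\in\{0,\dots,r_\ell\}$, launch a Poisson number of *children*, with mean $\mu_{\ell,s}$. They are independent agents with level $\ell-1$, target $j$ and start state $X'$, delayed by $s$ steps.
3. In each step, execute all pieces that some child executes in this step and that the agent has not executed before. If this would make $\|E_t\|>\Delta_\ell$, *quit* instead and execute nothing from then on.

Children ignore each other. Each proceeds as if it were alone, and the parent only removes duplicate work. Until the parent quits, it has executed every piece that a child has executed, so it has the information needed to simulate the children.

By induction, an agent is a plan starting from $X$. It executes only pieces of jobs $j\preceq k$, at most $2^\ell$ pieces of each job, and a total load of at most $\Delta_\ell$ on each resource.

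**Regular agents.** Fix the instance and the state $X'$ of a phase. We record each child with its target, its delay and its complete run, as if the parent never quit. The children then form a Poisson process $\Pi$ with a finite intensity measure $\nu$.

Let $\Lambda_v(t)$ be the expected number of children that execute piece $v$ in the first $t$ steps of the phase. Call the phase *regular* if the following hold.

- **(R1)** Every $j\preceq k$ is the target of some child.
- **(R2)** Whenever $\Lambda_v(t)\ge K$, some child executes $v$ in the first $t$ steps.
- **(R3)** Whenever $\sum_va_{iv}\min\{\Lambda_v(t),K\}\ge10K\Delta_\ell$, the set of pieces executed by children in the first $t$ steps has load above $\Delta_\ell$ on resource $i$.

An agent is *regular* if all phases that it starts, and all children in these phases, are regular. Agents of level $0$ are regular.

**Lemma 3.4.** *An agent of level $h$ is regular with probability at least $1-(nd)^{-5}$.*

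*Proof.* Consider one phase. For a fixed job, (R1) fails with probability at most $e^{-K}$. The same holds for (R2) and a fixed piece, because only the first $t$ with $\Lambda_v(t)\ge K$ matters. At most $(n+1)2^h$ pieces can be executed at all.

For (R3), fix $i$ and the first $t$ for which the premise holds. Split $\Pi$ into $K$ independent processes of intensity $\nu/K$. For one of them, let $V$ be the load on $i$ of the set of pieces executed in the first $t$ steps. Let $x_v=\Lambda_v(t)/K$. Let $x_{vv'}$ be the expected number of children in this process that execute both $v$ and $v'$ in these steps. Then
$$\mathbb EV=\sum_va_{iv}(1-e^{-x_v})\ge\frac12\sum_va_{iv}\min\{x_v,1\}\ge5\Delta_\ell.$$
The indicators that $v$ and $v'$ are executed have covariance
$$e^{-x_v-x_{v'}+x_{vv'}}(1-e^{-x_{vv'}})\le e^{-x_v}x_{vv'}.$$
Each child has load at most $\Delta_\ell$, so $\sum_{v'}a_{iv'}x_{vv'}\le\Delta_\ell x_v$. Consequently,
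$$\operatorname{Var}V\le\Delta_\ell\sum_va_{iv}x_ve^{-x_v}\le\Delta_\ell\,\mathbb EV.$$
Chebyshev's inequality gives $\Pr[V\le\Delta_\ell]\le5/16<1/e$. The $K$ processes are independent, so (R3) fails for $i$ with probability at most $e^{-K}$.

A phase is thus irregular with probability at most $\eta=(nd)^3e^{-K}$. It has at most $2K(n+1)$ children in expectation. The largest probability $\eta_\ell$ that an agent of level $\ell$ is irregular therefore satisfies $\eta_\ell\le2\eta+4K(n+1)\eta_{\ell-1}$, with $\eta_0=0$. Since $h\le L+2$ and $\ln(5Kn)\le L$, we obtain
$$\eta_h\le(5Kn)^h\eta\le e^{L(L+2)+3L-2L^2}\le(nd)^{-5}.\qquad∎$$

**Progress.** Suppose that $H$ has a schedule of length at most $D$. Whenever a job completes in that schedule, pause all others and run it alone until its size is rounded up to whole pieces. Then append the final job.

With time measured in units of $\delta$, this *reference schedule* has length at most $2n+1\le2^h$, and every piece takes at least one unit of time. For an integer $\theta\ge0$, let $X_\theta$ be the set of pieces that it starts strictly before time $\theta$.

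**Lemma 3.5.** *Consider a regular agent with level $\ell$ and target $k$. Suppose that its start state $X$ contains all pieces in $X_\theta$ that belong to jobs $j\preceq k$. Then $X\cup E_{T_\ell}$ contains all pieces of $k$ in $X_{\theta+2^\ell}$.*

*Proof.* We use induction on $\ell$. For $\ell=0$, at most one piece of $k$ starts in $[\theta,\theta+1)$. Its predecessors start before $\theta$ and hence lie in $X$. The piece is thus in $X$ or is executed.

Let $\ell\ge1$. We may assume that $k$ starts before $\theta+2^\ell$ in the reference schedule. That schedule then processes all pieces of jobs $j\prec k$ outside $X$ entirely within $[\theta,\theta+2^\ell]$. These pieces have load at most $2^\ell$ on every resource. The children together execute at most $2^\ell$ pieces of $k$. So the load never exceeds $\Delta_\ell$, and the agent does not quit.

In each phase, every $j\preceq k$ is the target of a regular child. By induction, the state after the first phase contains all pieces of these jobs in $X_{\theta+2^{\ell-1}}$. The state after the second phase contains all their pieces in $X_{\theta+2^\ell}$. ∎

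**Congestion.** Call a function of sets of pieces *decreasing* if adding pieces to its arguments never increases it. Let $\mathbf 1_{\rm reg}$ indicate that an agent is regular. The next lemma says that a piece is unlikely to be executed in a heavy batch, even after any decreasing reweighting of the agent's history.

**Lemma 3.6.** *For every agent of level $\ell\le h$, every resource $i$, step $t$ and piece $u$, and every decreasing function $g\ge0$,*
$$\mathbb E\big[\mathbf 1_{\rm reg}\,e^{a_i(B_t)}\,\mathbf 1_{u\in B_t}\,g(E_1,\dots,E_t)\big]\le e^{1+\ell/h}\;\mathbb E\big[\mathbf 1_{u\in B_t}\,g(E_1,\dots,E_t)\big].\tag{2}$$

*Proof.* For $\ell=0$ we have $a_i(B_t)\le1$. Let $\ell\ge1$ and put $M=e^{1+(\ell-1)/h}<8$.

Condition on everything before the phase that contains step $t$. If the agent has already quit, both sides vanish. Otherwise, absorb the earlier history into $g$ and count steps from the start of the phase. Write $B_t(z)$ for the batch of child $z$ in step $t$. To break ties, give each child an independent uniform rank in $[0,1]$.

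*Step 1: Isolating the child that executes $u$.* For a set $P$ of children, let $\hat E_s(P)$ consist of the pieces that the agent executed before the phase and those that members of $P$ execute in the first $s$ steps. Define
$$\Gamma(z,P)=g\big(\hat E_1(P+z),\dots,\hat E_t(P+z)\big)$$
if both of the following conditions hold, and $\Gamma(z,P)=0$ otherwise:

- $\|\hat E_t(P+z)\|\le\Delta_\ell$;
- no member of $P$ executes $u$ before step $t$, or in step $t$ with a smaller rank than $z$.

Almost surely,
$$\mathbf 1_{u\in B_t}\,g(E_1,\dots,E_t)=\sum_{z\in\Pi}\mathbf 1_{u\in B_t(z)}\,\Gamma(z,\Pi-z).\tag{3}$$
The function $\Gamma$ is monotone in two ways. It does not increase when children are added to $P$. And once $P$ and the target, delay and rank of $z$ are fixed, it is a decreasing function of the history of $z$ up to step $t$.

*Step 2: Bounding the other children.* We may assume that
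$$\sum_va_{iv}\min\{\Lambda_v(t-1),K\}<10K\Delta_\ell.\tag{4}$$
Otherwise a regular agent quits before step $t$ by (R3), and the left side of (2) is zero.

Let $Z=\{v:\Lambda_v(t-1)<K\}$. After our conditioning, this set is not random. Define
$$y(z)=\mathbf 1_{\rm reg}(z)\,a_i(B_t(z)\cap Z),\qquad Y(P)=\sum_{z\in P}y(z).$$
If the agent is regular, then all children are regular, and $B_t\subseteq Z$ by (R2). In that case, every $z\in\Pi$ satisfies
$$a_i(B_t)\le a_i(B_t(z))+Y(\Pi-z).\tag{5}$$

We claim that $\mathbb Ee^{Y(\Pi)}\le e^{1/h}$. Let $\lambda_v$ be the expected number of children that execute $v$ in step $t$. Let $\pi_j(v,x)$ be the probability that a child with target $j$ executes $v$ in its own step $x$. Set the launch rates to zero outside $\{0,\dots,r_\ell\}$. Then (1) still holds as an upper bound, and it gives
$$\lambda_v=\sum_{j,x}\pi_j(v,x)\,\mu_{\ell,t-x}\le\frac{\Lambda_v(t-1)}{\sigma_\ell}+\mu_{\ell,0}\sum_{j,x}\pi_j(v,x).$$
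Using (4) and the load bound $\Delta_{\ell-1}$ of each child, we get
$$\sum_{v\in Z}a_{iv}\lambda_v\le\frac{10K\Delta_\ell}{\sigma_\ell}+\mu_{\ell,0}(n+1)\Delta_{\ell-1}\le\frac1{8h}.$$
Moreover,
$$e^{y(z)}-1\le y(z)e^{y(z)}\le\sum_{v\in Z}a_{iv}\,\mathbf 1_{v\in B_t(z)}\,\mathbf 1_{\rm reg}(z)\,e^{a_i(B_t(z))}.$$
The induction hypothesis with $g=1$ gives $\int(e^y-1)\,d\nu\le M\sum_{v\in Z}a_{iv}\lambda_v\le1/h$. The exponential formula proves the claim.

*Step 3: Combining the bounds.* By (3), (5) and the Mecke equation, the left side of (2) is at most
$$\mathbb E\int\mathbf 1_{\rm reg}(z)\,e^{a_i(B_t(z))}\,\mathbf 1_{u\in B_t(z)}\,\Gamma(z,\Pi)\,e^{Y(\Pi)}\,\nu(dz).$$
Fix $\Pi$ and the target, delay and rank of $z$. Apply the induction hypothesis to the run of $z$, with the decreasing function $\Gamma(\cdot,\Pi)$. This bounds the expression by
$$M\int\mathbf 1_{u\in B_t(z)}\;\mathbb E\big[\Gamma(z,\Pi)\,e^{Y(\Pi)}\big]\,\nu(dz).$$
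Adding points to $\Pi$ does not increase $\Gamma(z,\Pi)$ and does not decrease $Y(\Pi)$. By the Harris inequality and Step 2, the last expression is at most
$$Me^{1/h}\int\mathbf 1_{u\in B_t(z)}\;\mathbb E\,\Gamma(z,\Pi)\,\nu(dz).$$
By the Mecke equation and (3), this equals the right side of (2). ∎

*Proof of Theorem 3.2.* Run the agent of level $h$ whose target is the final job and whose start state is empty. Stop it before the first batch with $\|B_t\|>\kappa$. Lemma 3.6 with $g=1$ gives
$$\Pr[\text{regular},\ u\in B_t,\ a_i(B_t)>\kappa]\le e^{2-\kappa}\Pr[u\in B_t].$$
Sum over $i$, $t$ and $u$. The agent executes at most $(n+1)2^h$ pieces, so the probability that it is regular and gets stopped is at most $d(n+1)2^he^{2-\kappa}\le(nd)^{-5}$.

By Lemma 3.4, the agent is regular and is not stopped with probability at least $1-(nd)^{-4}$. If $H$ has a schedule of length at most $D$, then Lemma 3.5 with $\theta=0$ shows that such an agent executes the final job. It has then executed all pieces of $H$. ∎

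### 3.4 A Learning-Augmented Algorithm

Suppose that a graph prediction has the correct jobs, weights and demands, and that its graph $\hat G$ implies all true precedence constraints. We then define its error as $\hat\eta=\mathrm{Opt}(\hat G)/\mathrm{Opt}$, where $\mathrm{Opt}(\hat G)$ is the optimal cost under $\hat G$. For all other predictions, let $\hat\eta=\infty$. Applying Theorem 3.1 to $\hat G$ and then Proposition 2.1 gives the following.

**Corollary 3.7.** *For online precedence constraints with a graph prediction, there is a randomized non-clairvoyant algorithm with competitive ratio $O(\min\{\hat\eta\log^9(nd),\ \omega\})$.*

## 4 Limits of Graph Predictions

The bounds in this section are for makespan, and hence also hold for total weighted completion time. We use the random tree of [GKS21]. Take a complete $b$-ary out-tree of depth $b$ and a uniformly random path from the root to a leaf. Call the $b^2$ children of nodes on the path *live*.

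**Proposition 4.1.** *On $b$ dedicated machines with $O(b^b)$ jobs and a known graph, every non-clairvoyant algorithm has competitive ratio at least $b/4$.*

*Proof.* Live nodes have size $1$, all others have size $0$, and nodes of depth $i$ use machine $i$. Processing the path first gives makespan at most $2b$. An algorithm cannot tell the next path node from its $b-1$ siblings before completing it. It therefore needs expected time at least $b/2$ for each depth. ∎

On *related machines* with speeds $s_1\ge\dots\ge s_m$, a rate vector is feasible if and only if every set of $k$ jobs has total rate at most $s_1+\dots+s_{\min\{k,m\}}$ [HLS77]. These are fewer than $2^n$ packing constraints. We choose speeds for which the loss in the random tree can be multiplied by recursion.

**Theorem 4.2.** *For every $\varepsilon>0$ and infinitely many $m$, every randomized non-clairvoyant algorithm has competitive ratio $\Omega(m^{1/4-\varepsilon})$ on $m$ related machines. This holds for a known series-parallel graph with $m^{O_\varepsilon(1)}$ jobs of size $0$ or $1$.*

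*Proof.* Let $s_i=i^{-1/2}$, and let $H_m$ be the $m$th harmonic number. Every vector $R\ge0$ with at most $m$ nonzero entries and $\|R\|_2\le1$ is feasible, because any $k\le m$ entries sum to at most $\sqrt k\le s_1+\dots+s_k$. Conversely, feasible vectors are dominated by convex combinations of assignments of jobs to machines, so they satisfy $\|R\|_2\le\sqrt{H_m}$.

*Construction.* Fix $b\ge12$. Let $G_0$ be one job of size $1$. To obtain $G_{\ell+1}$, replace each non-root node of the tree by a copy of $G_\ell$. All jobs in a copy precede all jobs in the copies below it. The live copies get independent random sizes by recursion, and all other jobs get size $0$.

The order $G_\ell$ is series-parallel and is not random. Exactly $m=b^{2\ell}$ of its at most $m^b$ jobs have size $1$.

*The optimum.* Process the $b$ copies on the path one after another. Then run the fewer than $b^2$ remaining live copies simultaneously, each slowed down by a factor $b$. By induction, this schedule has $\|R^t\|_2\le1$ throughout and length at most $(2b)^\ell$.

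*The algorithm.* Define the *effort* spent on a set of jobs as the time integral of the Euclidean norm of their rates. Let $A_\ell=(b^{3/2}/8)^\ell$. We claim that every non-clairvoyant algorithm, even with unrestricted rates, completes $G_\ell$ with effort below $A_\ell$ with probability at most $1/4$. This is clear for $\ell=0$.

Divide a run on $G_{\ell+1}$ into $b$ stages, where stage $i$ ends when the path copy of depth $i$ is completed. Call a stage *cheap* if the total effort during it is below $A_\ell\sqrt b/2$. Condition on the history before a stage, and consider the $b$ sibling copies that become available when it starts.

Compare with the *dummy run*, in which all jobs below these siblings have size $0$. The dummy run is independent of which sibling lies on the path, and it agrees with the true run until that sibling is completed.

Follow the dummy run as long as the effort of the stage is below $A_\ell\sqrt b/2$. By Minkowski's inequality, the squares of the efforts spent on the siblings sum to at most $A_\ell^2b/4$. So at most $b/4$ siblings receive effort $A_\ell$ or more.

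If we fix the sizes in all other siblings, the dummy run is a non-clairvoyant algorithm for a single sibling. By induction, it completes this sibling with effort below $A_\ell$ with probability at most $1/4$. The expected number of completed siblings is thus at most $b/2$, and the stage is cheap with conditional probability at most $1/2$.

By Hoeffding's bound, at least $b/4$ stages are not cheap, except with probability $e^{-b/8}\le1/4$. The effort is then at least $(b/4)\cdot A_\ell\sqrt b/2=A_{\ell+1}$. This proves the claim.

On our machines, the makespan is at least the effort divided by $\sqrt{H_m}$. The competitive ratio is therefore at least
$$\frac{3}{4\sqrt{H_m}}\Big(\frac{\sqrt b}{16}\Big)^{\ell}=\frac{3\,m^{1/4-2/\log_2b}}{4\sqrt{H_m}}.$$
Choose $b>2^{2/\varepsilon}$. ∎

For makespan on these machines, the exponent $1/4$ is tight, and it can be attained without the graph. Share the fastest $\min\{|F_t|,m\}$ machines equally among the front jobs.

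- If $|F_t|\ge\sqrt m$, the total rate is at least $m^{1/4}$, while the total work is at most $2\sqrt m\,\mathrm{Opt}$.
- Otherwise every front job has rate at least $m^{-1/4}$, while every chain has length at most $\mathrm{Opt}$.

The makespan is thus at most $3m^{1/4}\,\mathrm{Opt}$.

**Corollary 4.3.** *Let $\log_2n\le d\le2^n$. For at most $n$ jobs, at most $d$ packing constraints and a known graph, the optimal randomized non-clairvoyant competitive ratio is $(\log nd)^{\Theta(1)}$.*

*Proof.* The upper bound is Theorem 3.1. Proposition 4.1 gives the lower bound $\Omega(\log n/\log\log n)$. Theorem 4.2, applied with $\Theta(\log d)$ and at most $\log_2d$ jobs, gives the lower bound $(\log d)^{\Omega(1)}$. ∎

## 5 Short Predictions

On a single machine, the full graph gives ratio $2$ [JW24]. We show that no short summary of a general graph comes close.

**Theorem 5.1.** *For infinitely many $n$, every randomized non-clairvoyant algorithm for online precedence constraints on a single machine that receives a short prediction of $B\le n^{34/33}/10$ bits has competitive ratio $\Omega(n^{1/33})$. This holds for bipartite graphs with sizes and weights in $\{0,1\}$.*

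*Proof.* Let $t$ be a large multiple of $16$ and let $q=2^{t/16}$. By the Gilbert–Varshamov bound, there is a code $C\subseteq\{0,1\}^t$ with $q^2$ words and distance at least $t/4$.

A *point* is a pair $v=(v^0,v^1)$ of $t$-bit strings. For $x\in C$, let $\pi_x(v)$ be the string whose $r$th bit is the $r$th bit of $v^{x_r}$. An *$x$-cube* is a set of $2^t$ points obtained by fixing the $t$ bits that $\pi_x$ does not read. On an $x$-cube, $\pi_x$ is a bijection, while $\pi_{x'}$ takes at most $2^{3t/4}$ values for every other codeword $x'$.

*Construction.* There is a source $(v,i)$ of weight $0$ for each point $v$ and each $i\in[q]$. There is a sink $(x,y)$ of weight $1$ and size $0$ for each $x\in C$ and $y\in\{0,1\}^t$. Hence $n=q^{33}+q^{18}$.

For every point $v$ and codeword $x$, choose $c(v,x)\in[q]$ independently and uniformly. Add an edge from the source $(v,c(v,x))$ to the sink $(x,\pi_x(v))$. The prediction depends only on $c$.

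Independently, choose a uniform codeword $x$ and a uniform $x$-cube $Q$. The sources $(v,i)$ with $v\in Q$ get size $1$, and all other sources get size $0$.

The set of jobs revealed at time $0$ depends only on $(x,Q)$. Each of the $2^t$ *main* sinks $(x,y)$ waits for exactly one source. At most $N=q^22^{3t/4}=2^{7t/8}$ other sinks are waiting. Serving the main sinks first shows that $\mathrm{Opt}\le4^t+Nq2^t\le2\cdot4^t$.

It suffices to consider a deterministic predictor and a deterministic algorithm, which may be told $(x,Q)$. Let $M=q2^t/64$. Call a run *successful* if it completes at least half of the main sinks by time $M$.

*Counting successful runs.* Fix $(x,Q)$ and a value of the prediction. We count the vectors $c_{x,Q}=(c(v,x))_{v\in Q}$ that occur in successful runs. Number the completions of unit sources in order of time, breaking ties by name. There are at most $M$ such completions by time $M$.

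Record the numbers of the first $2^{t-1}$ completions that release a main sink. For each other waiting sink, record which of the first $M$ completions releases it, if any. This record determines the run up to the last of these $2^{t-1}$ completions, and hence $2^{t-1}$ entries of $c_{x,Q}$. For large $t$, the number of vectors is thus at most
$$(M+1)^N\binom M{2^{t-1}}q^{2^{t-1}}\le(M+1)^N\Big(\frac e{32}\Big)^{2^{t-1}}q^{2^t}\le2^{-2^t}q^{2^t}.$$

*Entropy.* Let $s_{x,Q}$ be the success probability given $(x,Q)$. By the count above, the conditional entropy of $c_{x,Q}$ given the prediction is at most $2^t\log_2q-2^ts_{x,Q}+1$.

The $q^22^t$ vectors $c_{x,Q}$ partition $c$ and are independent and uniform. Subadditivity of conditional entropy therefore gives
$$B\ge\sum_{x,Q}\big(2^ts_{x,Q}-1\big).$$
Since $B\le q^24^t/4$ for large $t$, the average success probability is at most $1/4+2^{-t}\le1/2$. An unsuccessful run costs at least $2^{t-1}M$. The expected cost is thus at least $q4^t/256$, and the competitive ratio is at least $q/512=\Omega(n^{1/33})$. ∎

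The theorem does not apply to predictions that depend on sizes, such as action predictions, or to arbitrary predictions that are recomputed from the current state of the schedule.

## 6 Final Remarks

For general precedence constraints, the graph is the right size-independent prediction as long as the environment has few packing constraints. It yields a polylogarithmic ratio, and it cannot be compressed to a few bits per job. On related machines, a subpolynomial ratio requires information about sizes.

Several questions remain. The exponent in Corollary 4.3 is not determined. Our algorithm is randomized, and simulating its agents takes quasi-polynomial time. We do not know whether a deterministic or a polynomial-time non-clairvoyant algorithm can match it. Finally, it would be interesting to decide whether ratio $m^{1/4}n^{o(1)}$ is achievable with a known graph for all machine speeds.
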